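\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Blin}{\mathcal B_{\rm lin}}
\newcommand{\Bgeo}{\mathcal B_{\rm geo}}
\newcommand{\Hm}{\mathcal H}
\newcommand{\claim}[1]{\smallskip\noindent\textbf{Claim #1.}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Flat points in fourth order Alt-Caffarelli problems]{Flat free boundary points in fourth order Alt-Caffarelli problems}
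\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Alt-Caffarelli problem, Biharmonic operator, Elastic energy, Free boundary, Singular set}

\begin{abstract}
We study local minimizers of a bending energy plus the measure of the set where a function lies above a smooth obstacle, without boundary or sign conditions. The bending energy is either the biharmonic energy or the Willmore energy of the graph, the latter under an a priori integrability assumption if $n\geq3$. We prove that in dimension $n\leq 3$ the free boundary has no flat points and is smooth. In higher dimensions it is smooth outside a closed set of dimension at most $n-3$. For the biharmonic energy both statements are sharp. Minimizers can have cusps in dimension four, even if the obstacle is zero, and every compact nowhere dense subset of $\R^{n-3}$ is the singular set of a minimizer for some smooth obstacle.
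\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the free boundary of minimizers of the \emph{fourth order Alt-Caffarelli energy}
\begin{equation}
\mathcal E_\theta(u):=\mathcal B(u)+\theta\,|\{u>\varphi\}|
\end{equation}
for functions $u$ on an open set $\Omega\subset\R^n$. Here $\theta>0$ is a weight, $\varphi\in C^\infty(\Omega)$ is a given \emph{obstacle}, which $u$ is allowed to cross, and $\mathcal B$ is one of the two bending energies
\[
\Blin(u):=\int(\Delta u)^2\dd x,\qquad
\Bgeo(u):=\int_{\mathrm{graph}(u)}H^2\dd\Hm^n,\quad H=\dv\frac{\nabla u}{\sqrt{1+|\nabla u|^2}} .
\]
For $\varphi=0$ the first choice gives the one-sided biharmonic Alt-Caffarelli problem of Dipierro, Karakhanyan and Valdinoci \cite{DKV}, a fourth order relative of \cite{AC}. For $\varphi=0$ and $n=1$ the second choice gives the problem for elastic graphs studied by M\"uller \cite{Mgraph}.

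We call $u\in W^{2,2}_{\rm loc}(\Omega)$ a \emph{minimizer} if for every open $U\Subset\Omega$ the energy in $U$ does not decrease when a function $\phi\in W^{2,2}$ with compact support in $U$ is added to $u$. This includes the solutions of the Dirichlet and of the Navier problem with arbitrary data. For $\Bgeo$ we require $u$ and $\phi$ to be locally Lipschitz, and if $n\geq3$ we also assume that $u\in W^{2,p}_{\rm loc}(\Omega)$ for some $p>n$. No such assumption is made for $\Blin$. Minimizers are of class $C^1$ (Lemma \ref{lem:var}), so we can define the \emph{free boundary} and the set of its \emph{flat points} by
\[
\Gamma:=\Omega\cap\partial\{u>\varphi\},\qquad \Sigma:=\{x\in\Gamma:\nabla u(x)=\nabla\varphi(x)\}.
\]
The set $\Sigma$ is exactly the set where $\Gamma$ fails to be a hypersurface (Remark \ref{rem:sing}). Three questions arise.
\begin{itemize}
\item[(Q1)] In which dimensions is $\Sigma$ always empty?
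\item[(Q2)] How large can $\Sigma$ be in the other dimensions?
\item[(Q3)] What does a minimizer look like near a point of $\Sigma$?
\end{itemize}

Earlier work treats $\varphi=0$. In \cite{DKV} the structure of $\Sigma$ is singled out as the main issue of the problem. It is shown there that $\Delta u\in BMO_{\rm loc}$, and that $\Gamma$ is a Lebesgue null set under an additional nondegeneracy assumption. For $n=2$ and positive Navier data, M\"uller \cite{M2D} proved that $\Sigma=\emptyset$, see also \cite{Mpoly,Maniso}. In \cite{Mgraph} he obtained the same conclusion for symmetric elastic graphs in one dimension, and he pointed out that the planar argument is tied to $n=2$. We know of no published answer to (Q1) or (Q2) for $n\geq3$, nor for $n=2$ and general data. The two-sided functional, in which $|\{u\neq0\}|$ is penalized, behaves differently, see \cite{GM1,GM2,LN,DHN}.

Our main result is

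\begin{theorem}[Regularity of the free boundary]\label{thm1}
Let $u$ be a minimizer of $\mathcal E_\theta$ with $\mathcal B=\Blin$ or $\mathcal B=\Bgeo$. Then $\Gamma\setminus\Sigma$ is a smooth hypersurface and $\Gamma$ has locally finite $\Hm^{n-1}$-measure.
\begin{itemize}
\item[(i)] If $n\leq3$, then $\Sigma=\emptyset$.
\item[(ii)] If $n\geq4$, then $\Sigma$ is covered by countably many $(n-3)$-dimensional Lipschitz graphs and a set of Hausdorff dimension at most $n-4$.
\end{itemize}
\end{theorem}

Neither part can be improved.

\begin{theorem}[Singular minimizers]\label{thm2}
Let $\mathcal B=\Blin$ and $n\geq4$, and write $x=(y,z)\in\R^3\times\R^{n-3}$.
\begin{itemize}
\item[(i)] For $\varphi=0$ there is a minimizer in a neighborhood of the origin such that $\{u>0\}=\{|y|<\rho(z_1)\}$, where $\rho$ is analytic and $\rho(t)=t^2+O(t^6)$. Its singular set is $\Sigma=\{y=0,\ z_1=0\}$.
\item[(ii)] For every compact set $K\subset\R^{n-3}$ without interior points there are a smooth obstacle $\varphi$ and a minimizer with $\Sigma=\{0\}\times K$.
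\end{itemize}
\end{theorem}

So the critical dimension of the biharmonic problem is four, with or without an obstacle, and $\Sigma$ can have positive $\Hm^{n-3}$-measure. The two theorems are the counterparts of Caffarelli's theorem on the singular set of the obstacle problem \cite{Caf} and of Schaeffer's examples \cite{Sch}. If one insists on $\varphi=0$, they leave the largest possible dimension of $\Sigma$ between $n-4$ and $n-3$.

Theorem \ref{thm1} is derived from the following answer to (Q3).

\begin{theorem}[Structure of flat points]\label{thm3}
Let $u$ be a minimizer of $\mathcal E_\theta$. Then $\Sigma$ is the disjoint union of three sets $\Sigma_-$, $\Sigma_+$ and $\Sigma_\infty$ with the following properties.
\begin{itemize}
\item[(i)] At $x_0\in\Sigma_-\cup\Sigma_+$ there is a symmetric matrix $A$ such that
\[
\nabla(u-\varphi)(x)=A(x-x_0)+o(|x-x_0|).
\]
On $\Sigma_-$ one has $A\leq0$ and $3\leq\rank A\leq n-1$. On $\Sigma_+$ one has $A\geq0$ and $\rank A\geq4$.
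\item[(ii)] At $x_0\in\Sigma_\infty$ one has $r^{-2}\sup_{B_r(x_0)}(u-\varphi)\to\infty$ as $r\to0$.
\item[(iii)] The set $\Sigma_+\cup\Sigma_\infty$ is empty if $n\leq3$ and has Hausdorff dimension at most $n-4$ if $n\geq4$.
\end{itemize}
\end{theorem}

In the setting of \cite{M2D} the set $\Sigma_-$ is empty, and one gains a dimension.

\begin{corollary}[Positive Navier data]\label{cor4}
Let $\Omega$ be a smooth bounded domain, let $u_0\in C^\infty(\overline\Omega)$ be positive, and let $u$ minimize $\Blin(u)+\theta|\{u>0\}|$ in $u_0+(W^{2,2}\cap W^{1,2}_0)(\Omega)$. Then $\{u=|\nabla u|=0\}$ is empty if $n\leq3$ and has Hausdorff dimension at most $n-4$ if $n\geq4$. Moreover,
\[
2\int_\Omega\Delta u\,\Delta\phi\dd x=-\theta\int_{\{u=0,\ \nabla u\neq0\}}\frac{\phi}{|\nabla u|}\dd\Hm^{n-1}\qquad\text{for all }\phi\in C_0^\infty(\Omega).
\]
\end{corollary}

The proofs use no monotonicity formula. We write the Hessian of $u$ as the potential of a nonnegative measure on $\{u=\varphi\}$. This device goes back to Caffarelli and Friedman \cite{CF} and is also the starting point of \cite{M2D}. For $n\geq3$ the kernel is, to leading order, a multiple of
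\[
|x|^{2-n}\big(I-(n-2)\,\hat x\otimes\hat x\big),\qquad \hat x:=x/|x|,
\]
and we exploit two of its algebraic properties.

First, its trace over every subspace of codimension two is nonnegative, which extends the semiconvexity found in \cite{CF}. Combined with the touching paraboloids of Caffarelli's nondegeneracy argument \cite{Caf}, this gives the rank bound on $\Sigma_-$.

Second, the quantity $2|A|^2-(\tr A)^2$ is almost conserved when the approximate Hessian $A$ at a flat point is followed through the scales. Hence, if $A$ is unbounded, it has two large positive eigenvalues. In the corresponding planes the area of the sublevel sets of $u-\varphi$ has a convex kink, and a minimizer cannot afford many such kinks. The ideas of tracking a quadratic polynomial through the scales and of ruling out singularities by instability come from the work of Andersson, Shahgholian and Weiss \cite{ASW} and of Monneau and Weiss \cite{MW} on the unstable obstacle problem.

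We proceed in three steps. Section 2 contains the variational inequality, the potential representation and the regularity of $\Gamma\setminus\Sigma$. Flat points are described in Section 3, which ends with the proofs of Theorems \ref{thm1} and \ref{thm3} and of Corollary \ref{cor4}. The examples of Theorem \ref{thm2} are constructed in Section 4.

\section{Preliminaries and previous work}

We assume that $\theta=1$. This is achieved by multiplying $u$ and $\varphi$ by $\theta^{-1/2}$ in the case of $\Blin$, and by dilating their graphs by $\theta^{1/2}$ in the case of $\Bgeo$. We set
\[
w:=u-\varphi,\qquad \alpha:=\tfrac14,
\]
and fix $\eta\in C_0^\infty(B_2)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_1$. Matrices carry the Frobenius norm. Positive constants $C,c$ may depend on $n$, $u$, $\varphi$ and on the point or compact set under consideration, but not on radii or other parameters.

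\subsection{Linear theory}
We recall two classical facts.
\begin{itemize}
\item[(L1)] Let $\mathcal Lv=\partial_{ij}(\mathbf a^{ijkl}\partial_{kl}v)$ be strongly elliptic with continuous coefficients, and let $v\in W^{2,2}_{\rm loc}$ solve $\mathcal Lv=\partial_{ij}F^{ij}$. If $F\in L^q_{\rm loc}$ with $2\leq q<\infty$, then $v\in W^{2,q}_{\rm loc}$. If $\mathbf a,F\in C^{0,\alpha}_{\rm loc}$, then $v\in C^{2,\alpha}_{\rm loc}$. If $\mathbf a\in C^1$ and $F\in W^{1,2}_{\rm loc}$, then $v\in W^{3,2}_{\rm loc}$. See \cite[Chapter 6]{Mor}.
\item[(L2)] Let $S$ be a $C^{k,\alpha}$ hypersurface, $k\geq1$, and let $v\in W^{1,2}_{\rm loc}$ solve the uniformly elliptic equation $\dv(a\nabla v)=\dv X+f$. If $a,X,f$ are piecewise $C^{k-1,\alpha}$, meaning up to $S$ from both sides, then $v$ is piecewise $C^{k,\alpha}$. See \cite[Chapter 3, \S16]{LU}.
\end{itemize}

\subsection{A variational inequality}
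For both energies the first variation has the form
\[
D\mathcal B(u)(\phi)=\int\gamma\,(a:D^2u)(a:D^2\phi)+b\cdot\nabla\phi\dd x .
\]
For $\Blin$ we have $a=I$, $\gamma=2$ and $b=0$. For $\Bgeo$ we have
\[
a=I-\frac{\nabla u\otimes\nabla u}{1+|\nabla u|^2},\qquad \gamma=\frac2{\sqrt{1+|\nabla u|^2}},
\]
and $b$ is a smooth function of $(\nabla u,D^2u)$ with $|b|\leq C|D^2u|^2$. Put $\mathbf a^{ijkl}:=\gamma a^{ij}a^{kl}$ and define the distribution $\mu:=-D\mathcal B(u)$. With $\mathcal L$ as in (L1) this reads
\begin{equation}\label{eq:EL}
\mathcal Lu=\dv b-\mu .
\end{equation}

\begin{lemma}\label{lem:var}
Let $u$ be a minimizer. Then $u\in W^{2,q}_{\rm loc}(\Omega)$ for all $q<\infty$, and $\mu$ is a nonnegative Radon measure supported in $\{w=0\}$. For every ball $B\Subset\Omega$ and all $\phi\in C_0^\infty(B)$ with $\phi\geq0$ and $|\nabla\phi|\leq1$ one has
\begin{equation}\label{eq:var}
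|\{0<w\leq\phi\}|-C\|D^2\phi\|_{L^2}^2\ \leq\ \int\phi\dd\mu\ \leq\ |\{-\phi<w\leq0\}|+C\|D^2\phi\|_{L^2}^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:morrey}
\mu(B\cap B_r(x))\leq Cr^{n-2}\qquad\text{for all }x\in\R^n,\ 0<r\leq1 .
\end{equation}
\end{lemma}

For $n\geq3$, summing \eqref{eq:morrey} over dyadic annuli gives the following estimates, in which $\beta>0$, $0<s\leq r$, and $\mu$ is restricted to $B$:
\begin{equation}\label{eq:dyadic}
\begin{gathered}
\int_{|x-\xi|\leq r}|x-\xi|^{2-n+\beta}\dd\mu(\xi)\leq C_\beta r^\beta,\qquad
\int_{|x-\xi|>r}|x-\xi|^{2-n-\beta}\dd\mu(\xi)\leq C_\beta r^{-\beta},\\
\int_{s<|x-\xi|\leq r}|x-\xi|^{2-n}\dd\mu(\xi)\leq C\Big(1+\log\frac rs\Big).
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:var}]\leavevmode

\claim{1} If $\mathcal B=\Bgeo$, then locally $u\in W^{2,p}$ for some $p>n$ with $p\geq2$.

This is clear for $n=1$ and assumed for $n\geq3$. Let $n=2$, and let $\mathrm{II}$ be the second fundamental form of the graph. The difference $H^2-|\mathrm{II}|^2$ is twice the Gauss curvature, whose integral is not changed by admissible variations. So $u$ also minimizes the energy with $|\mathrm{II}|^2$ in place of $H^2$. The density of this bending energy lies between $(1+|\nabla u|^2)^{-5/2}|D^2u|^2$ and $|D^2u|^2$. We compare $u$ with $u-\zeta(u-\ell)$, where $\ell$ is affine and $\zeta$ is a cutoff function between concentric balls $B_s\subset B_t$. This gives
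\[
\int_{B_s}|D^2u|^2\leq C\int_{B_t\setminus B_s}\Big(|D^2u|^2+\frac{|\nabla(u-\ell)|^2}{(t-s)^2}+\frac{|u-\ell|^2}{(t-s)^4}\Big)+Ct^2 .
\]
Hole filling and the Sobolev--Poincar\'e inequality turn this into a reverse H\"older inequality for $|D^2u|$, and Gehring's lemma yields the claim, see \cite[Chapter 6]{Giu}.

\claim{2} \eqref{eq:var} and \eqref{eq:morrey} hold.

For $\phi\in C_0^\infty(B)$ with $|\nabla\phi|\leq1$ we have
\[
\mathcal B(u+\phi)-\mathcal B(u)\leq-\langle\mu,\phi\rangle+C\|D^2\phi\|_{L^2}^2 .
\]
For $\Blin$ this is immediate. For $\Bgeo$, Taylor's formula bounds the remainder by $C\int(|D^2\phi|^2+|D^2u|^2|\nabla\phi|^2)$, and we use Claim 1 with the inequalities of H\"older and Sobolev. Comparing $u$ with $u-\phi$ and with $u+\phi$, where $\phi\geq0$, we obtain \eqref{eq:var}. Replacing $\phi$ by $t\phi$ in the first inequality and letting $t\downarrow0$ shows that $\langle\mu,\phi\rangle\geq0$, so $\mu$ is a Radon measure. The second inequality, applied in a slightly larger ball to $\phi=r^2\eta((\cdot-x)/r)$ with small $r$, gives $r^2\mu(B_r(x))\leq Cr^n$. Hence \eqref{eq:morrey} holds.

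\claim{3} $u\in W^{2,q}_{\rm loc}$ for all $q<\infty$.

The Newtonian potential of $\mu|_B$ lies in $L^q_{\rm loc}$ for all $q<\infty$. For $n\leq2$ this holds for any finite measure. For $n\geq3$, H\"older's inequality and \eqref{eq:dyadic} with $\beta=1/(q-1)$ give
\[
\Big(\int_B|x-\xi|^{2-n}\dd\mu(\xi)\Big)^q\leq C\int_B|x-\xi|^{1-n}\dd\mu(\xi)
\]
for bounded $x$, and the right hand side is locally integrable. For $\Blin$ the claim now follows from \eqref{eq:EL} and (L1). For $\Bgeo$ the coefficients are continuous by Claim 1, and $b\in L^{p/2}$. So locally $\dv b$ is the Laplacian of a function that lies in $L^q$ whenever $\frac1q>\max\{0,\frac2p-\frac1n\}$. By (L1) we may replace $p$ by any such $q$. Since $p>n$, finitely many steps prove the claim.

In particular $w\in C^1$. If $w\neq0$ on the support of $\phi\geq0$, the second inequality in \eqref{eq:var} for $t\phi$ with $t\downarrow0$ gives $\int\phi\dd\mu=0$. So $\mu$ is supported in $\{w=0\}$.
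\end{proof}

If $n\leq2$, we regard $u$ and $\varphi$ as functions of three variables that do not depend on the additional ones, and we replace $\mu$ by its product with Lebesgue measure. Then \eqref{eq:EL} remains true, \eqref{eq:var} persists by Fubini's theorem, and \eqref{eq:morrey} follows from \eqref{eq:var} as before. From here on, minimality enters the proofs of Theorems \ref{thm1} and \ref{thm3} only through Lemma \ref{lem:var}. \emph{We may therefore assume that $n\geq3$.}

\subsection{A potential representation}
Fix a ball $B\Subset\Omega$ and write $\mu$ for $\mu|_B$. Let $G$ be a radial function with $\nabla G(x)=|x|^{2-n}x$. Then
\[
D^2G(x)=|x|^{2-n}\big(I-(n-2)\hat x\otimes\hat x\big),\qquad \Delta^2G=-2(n-2)|\mathbb S^{n-1}|\,\delta_0 .
\]
For $\xi\in B$ define
\[
G_\xi(x):=\kappa(\xi)\,G(T(\xi)x),\qquad T:=a^{-1/2},\qquad \kappa:=\big(2(n-2)|\mathbb S^{n-1}|\,\gamma\sqrt{\det a}\big)^{-1}.
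\]
Then $\mathbf a^{ijkl}(\xi)\partial_{ijkl}G_\xi=-\delta_0$ and $|D^lG_\xi(x)|\leq C|x|^{4-n-l}$ for $l=1,2,3$. By Lemma \ref{lem:var}, the functions $\mathbf a$, $\kappa$ and $T$ belong to $C^{0,1/2}(\overline B)$.

\begin{lemma}\label{lem:rep}
There is $h\in C^{2,\alpha}_{\rm loc}(B)$ such that
\begin{equation}\label{eq:rep}
w(x)=h(x)+\int G_\xi(x-\xi)\dd\mu(\xi)\qquad\text{in }B .
\end{equation}
\end{lemma}

\begin{proof}
Call the integral $U(x)$. By the proof of Claim 3 above, $U\in W^{2,2}(B)$. By Fubini's theorem $\mathcal LU=-\mu+\partial_{ij}F^{ij}$, where
\[
F^{ij}(x):=\int\big(\mathbf a^{ijkl}(x)-\mathbf a^{ijkl}(\xi)\big)\,\partial_{kl}G_\xi(x-\xi)\dd\mu(\xi).
\]
Let $|x-x'|=r$. By \eqref{eq:dyadic}, the set $\{|x-\xi|\leq2r\}$ contributes at most $Cr^{1/2}$ to $F(x)$ and to $F(x')$. On its complement the two integrands differ by at most $Cr^{1/2}|x-\xi|^{2-n}$. Hence $|F(x)-F(x')|\leq Cr^{1/2}(1+|\log r|)$, and $F\in C^{0,\alpha}$. Since $b\in L^q(B)$ for all $q<\infty$, the distribution $\dv b$ is the Laplacian of a $C^{0,\alpha}$ function. Now $\mathcal L(u-U)=\dv b-\partial_{ij}F^{ij}$, and (L1) applies.
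\end{proof}

The \emph{approximate Hessian} of $w$ at the point $x$ and the scale $r$ is
\[
A(x,r):=D^2h(x)+\int_{|x-\xi|>r}D^2G_\xi(x-\xi)\dd\mu(\xi).
\]

\begin{lemma}\label{lem:exp}
For $x_0$ in a compact subset of $B$, small $r$, $|x-x_0|\leq r$ and $0<s\leq r$ one has
\begin{gather}
|\nabla w(x)-\nabla w(x_0)-A(x_0,r)(x-x_0)|\leq Cr,\label{eq:exp}\\
|A(x,s)-A(x_0,r)|\leq C\Big(1+\log\frac rs\Big).\label{eq:logosc}
\end{gather}
\end{lemma}

\begin{proof}
The contributions of $h$ are harmless. Split the integrals at $|\xi-x_0|=2r$. By \eqref{eq:dyadic}, the inner part contributes at most $Cr$ to $\nabla w(x)$ and $\nabla w(x_0)$, and at most $C$ to $A(x,r)$ and $A(x_0,r)$. On the outer part we use Taylor's formula and $\int_{|\xi-x_0|>2r}|\xi-x_0|^{1-n}\dd\mu\leq C/r$. This proves \eqref{eq:exp}, as well as \eqref{eq:logosc} for $s=r$. The general case follows from the third estimate in \eqref{eq:dyadic}.
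\end{proof}

\subsection{Free boundary points with slope}

\begin{prop}\label{prop:regular}
Near a zero of $w$ at which $\nabla w\neq0$, the set $S:=\{w=0\}$ coincides with $\Gamma$, it is a smooth hypersurface, and $\mu=|\nabla w|^{-1}\Hm^{n-1}|_S$.
\end{prop}

\begin{proof}
Locally $S=\Gamma$ is a $C^1$ hypersurface. Insert $t\phi$ in \eqref{eq:var}, divide by $t$ and let $t\downarrow0$. By the coarea formula both outer terms converge to $\int_S\phi/|\nabla w|\dd\Hm^{n-1}$. This identifies $\mu$. In particular $\mu(B_r(x))\leq Cr^{n-1}$ locally, and the splitting used in Lemma \ref{lem:rep} shows that the integral in \eqref{eq:rep} is of class $C^{2,\alpha}$. So $w\in C^{2,\alpha}$.

With $\chi:=\chi_{\{w>0\}}$ and $X:=\nabla w/|\nabla w|^2$ we have $\mu=\dv(\chi X)-\chi\dv X$. Hence $u\in W^{3,2}$ by (L1). The function $V:=\gamma\,a:D^2u$ equals $2\Delta u$ or $2H$, and for every $e\in\R^n$
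\[
\dv(a\nabla V)=\dv(b-V\dv a-\chi X)+\chi\dv X,\qquad \dv(\gamma a\nabla\partial_eu)=\partial_eV .
\]
Suppose that $S\in C^{k,\alpha}$ and that $w$ is piecewise $C^{k,\alpha}$ for some $k\geq2$. By (L2), the first equation shows that $V$ is piecewise $C^{k-1,\alpha}$. The second one then shows that $w$ is piecewise $C^{k+1,\alpha}$, and therefore $S\in C^{k+1,\alpha}$. Smoothness follows by induction.
\end{proof}

\section{Description of flat points}

Let $Z:=\{w=|\nabla w|=0\}$, so that $\Sigma=Z\cap\Gamma$. We fix $x_0\in Z\cap B$ and use $T(x_0)(x-x_0)$ as the new coordinate. This preserves \eqref{eq:var} and \eqref{eq:morrey} up to constants, as well as the form of \eqref{eq:rep}, and hence Lemma \ref{lem:exp}. The conclusions of this section do not depend on the choice of affine coordinates. We may thus assume that $x_0=0$ and $T(0)=I$. Then, with $\kappa_0:=\kappa(0)>0$,
\begin{equation}\label{eq:kernel}
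D^2G_\xi(x)=\kappa_0|x|^{2-n}\big(I-(n-2)\hat x\otimes\hat x+O(|\xi|^\alpha)\big).
\end{equation}
Consider the measure $\dd\nu(\xi):=|\xi|^{2-n}\dd\mu(\xi)$. We say that $x_0$ is of \emph{finite type} if $\nu$ has finite mass, and of \emph{infinite type} otherwise.

\subsection{Points of finite type}

\begin{prop}\label{prop:finite}
Let $0\in Z$ be of finite type. Then $A:=\lim_{r\to0}A(0,r)$ exists and $\nabla w(x)=Ax+o(|x|)$. Either $A\leq0$, or $A\geq0$ and $\rank A\geq4$.
\end{prop}

\begin{proof}
The limit exists because $\nu$ is finite, and $\mu(B_r)\leq r^{n-2}\nu(B_r)=o(r^{n-2})$. With $r=|x|$ we have
\[
\nabla w(x)-Ax=o(r)+\int\big(\nabla G_\xi(x-\xi)-\nabla G_\xi(-\xi)-D^2G_\xi(-\xi)x\big)\dd\mu(\xi).
\]
The set $\{|\xi|>2r\}$ contributes at most $Cr\int\min\{1,r/|\xi|\}\dd\nu=o(r)$. Let $\delta\in(0,1)$. By \eqref{eq:dyadic}, the set $\{|\xi|\leq2r\}$ contributes at most $C\delta r+C\delta^{3-n}r\,\nu(\overline{B_{2r}})$, as one sees by treating $|x-\xi|\leq\delta r$ separately in the first term. Letting first $r$ and then $\delta$ tend to zero proves the expansion.

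Thus $r^{-2}w(rx)\to q(x):=\frac12x\cdot Ax$ locally uniformly. Insert $\phi=tr^2\eta(\cdot/r)$ in the first inequality of \eqref{eq:var}, divide by $r^n$ and let $r\to0$. Fatou's lemma gives
\[
|\{x\in B_1:0<q(x)<t\}|\leq Ct^2\qquad\text{for all }t\in(0,1).
\]
If $A$ is indefinite, then $q$ has a regular zero in $B_1$ and the left hand side is at least $ct$, which is impossible. If $A\geq0$ has rank $k\geq1$, the left hand side is at least $ct^{k/2}$. Hence $k\geq4$.
\end{proof}

The next proposition is the reason for the number $n-3$ in Theorem \ref{thm1}.

\begin{prop}[Nondegeneracy]\label{prop:nondeg}
Let $0\in\Sigma$ be of finite type with $A\leq0$. Then $3\leq\rank A\leq n-1$.
\end{prop}

\begin{proof}
If $A$ had rank $n$, then $w$ would be negative in a punctured neighborhood of $0$, contrary to $0\in\Gamma$. Assume that $\rank A\leq2$. Choose orthonormal coordinates $x=(y,z)\in\R^2\times\R^{n-2}$ such that $A$ vanishes on $\{y=0\}$. The trace of $D^2G(x)$ equals $2|x|^{2-n}$, and its trace over the $z$-variables equals $(n-2)K(x)$, where
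\[
K(x):=\frac{|y|^2}{|x|^n}\geq0 .
\]
Let $\varepsilon>0$ be small. Choose $R>0$ so small that
\[
R^\alpha\leq\varepsilon,\qquad |A(0,R)-A|\leq\varepsilon,\qquad w(x)\leq\tfrac\varepsilon4|x|^2\ \text{ on }\overline{B_R}.
\]
All constants below are independent of $\varepsilon$ and $R$.

Since $0\in\Gamma$, there are points $p_j\to0$ with $w(p_j)>0$. Let $x_j$ be a maximum point of $w-\varepsilon|\cdot-p_j|^2$ on $\overline{B_R}$. Then
\[
\varepsilon|x_j-p_j|^2<w(x_j)\leq\tfrac\varepsilon4|x_j|^2 ,
\]
so $w(x_j)>0$ and $|x_j|\leq2|p_j|\to0$. By \eqref{eq:rep}, $w$ is of class $C^2$ near $x_j$, and $D^2w(x_j)\leq2\varepsilon I$ for large $j$.

\claim{1} For large $j$,
\begin{gather}
\int_{\overline{B_R}}K(x_j-\xi)\dd\mu(\xi)\leq C\varepsilon,\label{eq:Ksmall}\\
|\nabla w(x)-\nabla w(x_j)|\leq C_1|x-x_j|\quad\text{in }B_{R/2}(x_j).\label{eq:lip}
\end{gather}

Write
\[
D^2w(x_j)=M_j+M_j',\qquad M_j:=\int_{\overline{B_R}}D^2G_\xi(x_j-\xi)\dd\mu(\xi).
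\]
Then $M_j'\to A(0,R)$, so that $M_j\leq-A+4\varepsilon I$ for large $j$. Taking the trace and using \eqref{eq:kernel} we find
\begin{equation}\label{eq:newton}
\int_{\overline{B_R}}|x_j-\xi|^{2-n}\dd\mu(\xi)\leq C .
\end{equation}
Now take the trace over the $z$-variables only. The matrix $A$ does not contribute, and by \eqref{eq:newton} the error term in \eqref{eq:kernel} contributes at most $CR^\alpha\leq C\varepsilon$. This gives \eqref{eq:Ksmall}. Moreover, \eqref{eq:newton} and the bound on $M_j'$ show that $|A(x_j,r)|\leq C$ for all $r\leq R/2$. So \eqref{eq:lip} follows from \eqref{eq:exp}.

\claim{2} There is $c_0=c_0(n)\in(0,\frac14)$ such that for large $j$ there is $r\in(0,R/2]$ with
\[
|\{w>0\}\cap B_r(x_j)|=2c_0|B_r|,\qquad |\nabla w|\leq2C_1r\quad\text{in }B_r(x_j).
\]

If $\nabla w(x_j)\neq0$, put $r_j:=|\nabla w(x_j)|/C_1$, which is less than $R/2$ for large $j$. By \eqref{eq:lip}, $w$ is positive at all points $x\in B_{r_j}(x_j)$ for which $x-x_j$ and $\nabla w(x_j)$ enclose an angle less than $\pi/3$. Let $2c_0$ be the volume fraction of this sector. If $\nabla w(x_j)=0$, choose $r_j<R/2$ so small that $w>0$ in $B_{r_j}(x_j)$. In both cases $\{w>0\}$ fills at least the fraction $2c_0$ of $B_{r_j}(x_j)$, and the gradient bound holds for all $r\in[r_j,R/2]$.

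On the other hand, \eqref{eq:var} with $\phi=\varepsilon R^2\eta(\cdot/R)$ and \eqref{eq:morrey} give $|\{w>0\}\cap B_R|\leq C\varepsilon R^n$. If $\varepsilon$ is small, $\{w>0\}$ therefore fills less than the fraction $2c_0$ of $B_{R/2}(x_j)$. The claim follows by continuity.

\smallskip
Fix $\delta=\delta(n)>0$ such that $U:=\{x\in B_1:|y|>\delta\}$ satisfies $|B_1\setminus U|\leq c_0|B_1|$. This is a connected Lipschitz domain. Each of the sets $\{w>0\}$ and $\{w\leq0\}$ meets $U':=x_j+rU$ in a set of measure at least $c_0|B_r|$. We apply the $L^1$-Poincar\'e inequality on $U'$ to $v_t:=\min\{w_+/t,1\}$ and let $t\downarrow0$. This yields
\[
cr^{n-1}\leq\liminf_{t\downarrow0}\int_{U'}|\nabla v_t|\dd x
\leq2C_1r\,\limsup_{t\downarrow0}\frac{|\{0<w<t\}\cap U'|}{t}\leq Cr\,\mu(\overline{U'}).
\]
In the last step we used \eqref{eq:var} for $t\phi$, and then let $\phi$ decrease to the characteristic function of $\overline{U'}$. On $\overline{U'}$, which lies in $B_R$ for large $j$, we have $K(x_j-\xi)\geq\delta^2r^{2-n}$. So the integral in \eqref{eq:Ksmall} is bounded from below by a positive constant that does not depend on $\varepsilon$. For small $\varepsilon$ this is a contradiction.
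\end{proof}

\subsection{Points of infinite type}
For large $j\in\mathbb N$ put $A_j:=A(0,2^{-j})$ and $\lambda_j:=\tr A_j$.

\begin{prop}\label{prop:two}
Let $0\in Z$ be of infinite type. Then $\lambda_j\to\infty$. For large $j$ one has $|A_j|\leq\lambda_j$, and the two largest eigenvalues of $A_j$ are at least $\lambda_j/(4n)$.
\end{prop}

\begin{proof}
Let $S_j:=\{2^{-j-1}<|\xi|\leq2^{-j}\}$ and $\nu_j:=\nu(S_j)$. Then $\nu_j\leq C$ by \eqref{eq:morrey}, and $\sum_j\nu_j=\infty$. By \eqref{eq:kernel},
\[
E_j:=A_{j+1}-A_j=\kappa_0\int_{S_j}\big(I-(n-2)\hat\xi\otimes\hat\xi\big)\dd\nu+O(2^{-\alpha j}).
\]
In particular $|A_j|\leq Cj$ and $\tr E_j=2\kappa_0\nu_j+O(2^{-\alpha j})$. Hence $\lambda_j=2\kappa_0\sum_{i<j}\nu_i+O(1)\to\infty$.

Integrating \eqref{eq:exp} we get $|w(\xi)-\frac12\xi\cdot A_j\xi|\leq C4^{-j}$ on $S_j$. Since $w=0$ on the support of $\mu$, it follows that
\[
|\hat\xi\cdot A_j\hat\xi|\leq C\qquad\text{for $\nu$-almost every }\xi\in S_j .
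\]
Define $Q(A):=2|A|^2-(\tr A)^2$. Then
\begin{align*}
Q(A_{j+1})-Q(A_j)&=4A_j:E_j-2\lambda_j\tr E_j+Q(E_j)\\
&=-4(n-2)\kappa_0\int_{S_j}\hat\xi\cdot A_j\hat\xi\dd\nu+Q(E_j)+O(j2^{-\alpha j}),
\end{align*}
because the two terms $\pm4\kappa_0\lambda_j\nu_j$ cancel. The right hand side is $O(\nu_j+j2^{-\alpha j})$. Summing up, we find $Q(A_j)=O(\lambda_j)$, that is, $|A_j|^2=\frac12\lambda_j^2+O(\lambda_j)$. So $|A_j|\leq\frac34\lambda_j$ for large $j$. If $a_1\geq a_2$ are the two largest eigenvalues, then
\[
\lambda_j\leq a_1+(n-1)a_2\leq\tfrac34\lambda_j+(n-1)a_2 .\qedhere
\]
\end{proof}

We now use the two convex directions to count the flat points nearby. Below, $\Hm^s_\infty$ denotes the $s$-dimensional Hausdorff content.

\begin{prop}\label{prop:cover}
Let $0\in Z$ be of infinite type. Then $n\geq4$, and for every $s>n-4$
\[
\lim_{r\to0}r^{-s}\,\Hm^s_\infty(Z\cap B_r)=0 .
\]
\end{prop}

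\begin{proof}
It suffices to consider $r=2^{-j}$ with $j$ large. Write $A=A_j$ and $\lambda=\lambda_j$, and put
\[
W(x):=r^{-2}w(rx),\qquad L:=\lceil\lambda^{1/4}\rceil,\qquad\sigma:=2^{-L},\qquad M:=\sqrt{24n}.
\]
Choose orthonormal coordinates $x=(y,z)\in\R^2\times\R^{n-2}$ in which $A$ is diagonal and the two largest eigenvalues $a_1,a_2\in[\lambda/(4n),\lambda]$ belong to $y$. Let $v$ be the convolution of $W$ with a radial mollifier supported in $B_\sigma$. We apply \eqref{eq:exp} at the point $rx$ and the scale $r\sigma$, and use \eqref{eq:logosc}. This gives, in $B_{3M}$,
\begin{equation}\label{eq:moll}
|D^2v-A|\leq CL,\qquad|\nabla v-\nabla W|\leq C\sigma,\qquad|v-W|\leq C\lambda\sigma^2 .
\end{equation}
Lemma \ref{lem:exp} at the origin also gives $|W(x)-\frac12x\cdot Ax|\leq C$ in $B_{3M}$. For $|z|\leq2$ and $M\leq|y|\leq2M$ we have $\frac12x\cdot Ax\geq\lambda$, and hence $W>2$ and $v>2$. For $|z|\leq2$ the function $v(\cdot,z)$ is strictly convex on the disk $D:=\{|y|\leq M\}$, and it is larger on $\partial D$ than at $y=0$. So it has a unique minimum point $y(z)$, which is interior. Define
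\[
\psi(z):=v(y(z),z),\qquad N_z(\tau):=|\{y\in D:v(y,z)\leq\tau\}|\quad(\tau\leq2),
\]
and put $\delta:=L/\lambda$ and $\omega:=2\pi/\sqrt{a_1a_2}$. Note that $\omega$ is comparable to $1/\lambda$.

\claim{1} $N_z$ is $2\omega$-Lipschitz, and for $\tau\in[0,1]$
\[
N_z(\tau)+N_z(-\tau)-2N_z(0)\geq\omega\Big((\tau-|\psi(z)|)_+-C\delta\min\Big\{\tau,\frac{\tau^2}{|\psi(z)|}\Big\}\Big).
\]

Fix $z$ and use the coordinates $y=y(z)+\varrho\,(a_1^{-1/2}\cos\vartheta,\,a_2^{-1/2}\sin\vartheta)$. Along each ray, $v$ is a function $f(\varrho)$ with $f(0)=\psi$, $f'(0)=0$ and $|f''-1|\leq C\delta$. For $\psi<\tau\leq2$ let $\varrho=\varrho(\tau,\vartheta)$ solve $f(\varrho)=\tau$. Then $N_z(\tau)$ is $\omega$ times the average of $\varrho^2/2$ over $\vartheta$, and
\[
\frac{\partial}{\partial\tau}\frac{\varrho^2}2=\frac\varrho{f'}=1+O(\delta),\qquad
\frac{\partial^2}{\partial\tau^2}\frac{\varrho^2}2=\frac{f'-\varrho f''}{(f')^3}=O\Big(\frac\delta{\tau-\psi}\Big).
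\]
Hence $N_z(\tau)=\omega((\tau-\psi)_++e(\tau))$, where $e$ is continuous, vanishes for $\tau\leq\psi$, and satisfies $|e'|\leq C\delta$ and $|e''|\leq C\delta/(\tau-\psi)$ for $\tau>\psi$. The second difference of $(\cdot-\psi)_+$ at $0$ with step $\tau$ equals $(\tau-|\psi|)_+$. The second difference of $e$ is always $O(\delta\tau)$, and it is $O(\delta\tau^2/|\psi|)$ if $|\psi|\geq2\tau$. The claim follows.

\claim{2} $|\{z:|z|\leq\frac32,\ |\psi(z)|\leq\frac\sigma2\}|\leq C\lambda\sigma$.

Fix $\zeta\in C_0^\infty(\{|z|<2\})$ with $0\leq\zeta\leq1$ and $\zeta=1$ for $|z|\leq\frac32$. For $t\in[\sigma,1]$ let $\phi(y,z):=t\zeta(z)\eta(y/M,0)$. We compare the two outer terms of \eqref{eq:var} for the test function $r^2\phi(\cdot/r)$ and rescale. This gives
\[
|\{0<W\leq\phi\}|-|\{-\phi<W\leq0\}|\leq Ct^2 .
\]
Both sets lie in $\{y\in D\}$, where $\phi=t\zeta(z)$. On the slice at $z$, the left hand side is therefore the second difference with step $t\zeta(z)$ of the area of the sublevel sets of $W(\cdot,z)$. By \eqref{eq:moll} and the Lipschitz bound, these areas differ from $N_z$ by at most $C\omega\lambda\sigma^2\leq Ct^2$. So Claim 1 yields
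\begin{equation}\label{eq:slice}
\int(t\zeta-|\psi|)_+\dd z\leq C\lambda t^2+C\delta\int\min\Big\{t\zeta,\frac{t^2\zeta^2}{|\psi|}\Big\}\dd z .
\end{equation}

The last term can be absorbed. For $\tau>0$ and $p\geq0$ one has
\[
\min\{\tau,\tau^2/p\}\leq8\sum_{i\geq1}4^{-i}(2^i\tau-p)_+ .
\]
Indeed, if $p\leq\tau$ the term $i=1$ suffices, and otherwise the term with $2^{i-2}\tau<p\leq2^{i-1}\tau$ does. Define $m(t):=t^{-2}\int(t\zeta-|\psi|)_+\dd z$ for all $t>0$, and note that $m(t)\leq C/t$. Then \eqref{eq:slice} implies
\[
m(t)\leq C\lambda+C\delta\sum_{i\geq1}m(2^it)\qquad\text{for }t\in[\sigma,1].
\]
So $m^*:=\max_{0\leq i\leq L}m(2^{-i})$ satisfies $m^*\leq C\lambda+C\delta(Lm^*+1)$. Since $\delta L=L^2/\lambda\to0$, we get $m(\sigma)\leq m^*\leq C\lambda$ for large $j$. This proves the claim.

\claim{3} Let $d:=c_1\sqrt{\sigma/\lambda}$ with a small constant $c_1$. If $(\bar y,\bar z)\in B_1$ is a point at which $W$ and $\nabla W$ vanish and $|z-\bar z|\leq d$, then $|y(z)-\bar y|\leq Cd$ and $|\psi(z)|\leq\sigma/2$.

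For large $j$ we have $\sigma\leq d\leq\frac12$. By \eqref{eq:moll} and Taylor's formula at $(\bar y,\bar z)$,
\[
|v(\bar y,z)|\leq C\lambda d^2,\qquad|\nabla_yv(\bar y,z)|\leq C\lambda d ,
\]
with $C$ independent of $c_1$. Since $D_y^2v\geq c\lambda I$, this gives $|y(z)-\bar y|\leq Cd$ and $|\psi(z)|\leq C\lambda d^2=Cc_1^2\sigma$. The claim follows.

\smallskip
Now choose a maximal family of points of $(r^{-1}Z)\cap B_1$ whose $z$-components have mutual distance at least $d$. The balls of radius $d/2$ about these components are disjoint and, by Claim 3, lie in the set of Claim 2. So the number $N$ of points satisfies
\[
1\leq N\leq C\lambda\sigma d^{2-n}\leq C\lambda^2d^{4-n}.
\]
Since $d\leq2^{-\lambda^{1/4}/2}$, we have $\lambda^2d^\varepsilon\to0$ as $j\to\infty$ for every $\varepsilon>0$. This excludes $n=3$. By maximality and Claim 3, the balls of radius $Cd$ about the $N$ points cover $(r^{-1}Z)\cap B_1$. Hence
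\[
r^{-s}\Hm^s_\infty(Z\cap B_r)\leq C\lambda^2d^{\,s+4-n}\to0 .\qedhere
\]
\end{proof}

\subsection{Proofs of the regularity results}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\Sigma_\infty$ be the set of points of $\Sigma$ of infinite type. By Proposition \ref{prop:finite}, the remaining points split into the set $\Sigma_-$ where $A\leq0$ and the set $\Sigma_+$ where $A\geq0$ and $\rank A\geq4$. Together with Proposition \ref{prop:nondeg} this gives (i). Part (ii) follows from Proposition \ref{prop:two} and \eqref{eq:exp}.

Next we show that the set $E_k$ of points of finite type with $\rank A\geq k$ is covered by countably many Lipschitz graphs of dimension $n-k$. For $x_0\in E_k$ the expansion of $\nabla w$ gives $\dist(x-x_0,\ker A)=o(|x-x_0|)$ as $x\to x_0$ in $Z$. Fix a sufficiently dense finite family of $(n-k)$-dimensional subspaces $V_i$. Then $E_k$ is the union of the sets $E_{k,i,l}$, $l\in\mathbb N$, of those $x_0\in E_k$ for which
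\[
\dist(x-x_0,V_i)\leq\tfrac12|x-x_0|\qquad\text{for all }x\in Z\cap B_{1/l}(x_0).
\]
Every subset of $E_{k,i,l}$ of diameter less than $1/l$ lies on a Lipschitz graph over $V_i$. In particular $\Sigma_+$ has dimension at most $n-4$, and it is clearly empty if $n=3$.

By Proposition \ref{prop:cover}, $\Sigma_\infty$ is empty if $n=3$. Let $n\geq4$ and $s>n-4$. Every set $E\subset\R^n$ satisfies $\limsup_{r\to0}r^{-s}\Hm^s_\infty(E\cap B_r(x))>0$ at $\Hm^s$-almost every $x\in E$, see \cite[Theorem 3.6]{Sim}. So Proposition \ref{prop:cover} implies $\Hm^s(\Sigma_\infty)=0$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Smoothness of $\Gamma\setminus\Sigma$ is Proposition \ref{prop:regular}. For $n=3$ the condition $3\leq\rank A\leq n-1$ cannot be met, so Theorem \ref{thm3} gives $\Sigma=\emptyset$. This also settles $n\leq2$, by the reduction after Lemma \ref{lem:var}. For $n\geq4$ we have $\Sigma_-\subset E_3$, and (ii) follows from the previous proof. Finally, $\Hm^{n-1}(\Sigma)=0$, and on $\Gamma\setminus\Sigma$ the measure $\Hm^{n-1}$ equals $|\nabla w|\,\mu$, which is locally finite.
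\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
As in \cite{M2D} we first note that $\Delta u\geq0$. Indeed, let $0\leq g\in C_0^\infty(\Omega)$, and let $\phi$ solve $\Delta\phi=g$ with zero boundary values. Then $\phi\leq0$, so adding $t\phi$ with $t>0$ does not increase the measure term. Letting $t\downarrow0$ gives $\int g\,\Delta u\geq0$.

If $\Delta u\equiv0$, then $u>0$ and there is nothing to prove. Otherwise $\Delta u$ is superharmonic by \eqref{eq:EL}, and its lower semicontinuous representative is positive everywhere in $\Omega$. By \eqref{eq:rep}, its value at a point of $Z$ of finite type is $\tr A$. So the alternative $A\leq0$ in Proposition \ref{prop:finite} does not occur. At all other points of $Z$ the function $u$ takes positive values arbitrarily nearby, by Propositions \ref{prop:finite} and \ref{prop:two}. Hence $Z=\Sigma_+\cup\Sigma_\infty$, and Theorem \ref{thm3} (iii) applies. By \eqref{eq:morrey}, $\mu$ gives no mass to sets of dimension less than $n-2$. So $\mu(Z)=0$, and the formula follows from Proposition \ref{prop:regular}.
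\end{proof}

\begin{remark}\label{rem:sing}
The free boundary is not a $C^1$ hypersurface near any point of $\Sigma$. At such a point, suitable rescalings of $w$ converge locally uniformly to a quadratic form with two eigenvalues of the same strict sign. This form would have to vanish on the tangent hyperplane, which is impossible.
\end{remark}

\section{Singular minimizers}

In this section $\mathcal B=\Blin$ and $n\geq4$. We write $x=(y,z)\in\R^3\times\R^{n-3}$ and $r=|y|$, and we work in a cylinder $\Omega=\{r<R\}\times D$, where $D\subset\R^{n-3}$ is an open ball. The positivity set of $w$ will be a tube $\{r<\rho(z)\}$ that pinches where $\rho=0$. We first show that a steep critical point of this shape is a minimizer.

\begin{lemma}[Minimality criterion]\label{lem:crit}
Let $\Lambda\geq12$, let $\rho:D\to[0,R)$ be continuous and let $u\in W^{2,2}(\Omega)$. Suppose that $w=u-\varphi=w(r,z)$ is continuous, of class $C^2$ in $r\in(0,R)$, and zero for $r=\rho(z)$. Suppose that $\beta:=-w_r/(\Lambda r)$ satisfies
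\begin{equation}\label{eq:beta}
\beta\geq1,\qquad r\beta_r\leq\tfrac12\beta\qquad\text{for }0<r<R,
\end{equation}
and that for all $\phi\in C_0^\infty(\Omega)$
\begin{equation}\label{eq:crit}
2\int_\Omega\Delta u\,\Delta\phi\dd x=-\int_{\{\rho>0\}}\frac{\rho(z)}{\Lambda\beta(\rho(z),z)}\int_{\mathbb S^2}\phi(\rho(z)e,z)\dd\Hm^2(e)\dd z .
\end{equation}
Then $u$ is a minimizer of $\mathcal E_1$.
\end{lemma}

\begin{proof}
Let $\phi\in W^{2,2}$ have compact support in $\Omega$. For $e\in\mathbb S^2$ and $z\in D$ put
\[
f(r):=\phi(re,z),\qquad I:=\int_0^R\big(2f'^2+r^2f''^2\big)\dd r .
\]
Hardy's inequality in $\R^3$, applied to $\nabla_y\phi$, gives
\begin{equation}\label{eq:hardy}
\int_D\int_{\mathbb S^2}I=\int_\Omega\Big(2\frac{\phi_r^2}{r^2}+\phi_{rr}^2\Big)\dd x\leq9\int_\Omega|D^2\phi|^2\dd x=9\int_\Omega(\Delta\phi)^2\dd x .
\end{equation}
For almost every $(e,z)$ we have $I<\infty$. Integrating $(rf'^2)'=f'^2+2rf'f''$ from $r$ to $R$ we find $rf'(r)^2\leq I$, and hence
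\begin{equation}\label{eq:half}
|f(r)-f(r')|\leq2\big|\sqrt r-\sqrt{r'}\big|\sqrt I\qquad\text{for }r,r'\in[0,R].
\end{equation}
In particular \eqref{eq:crit} extends to our $\phi$ by density. Consequently
\[
\mathcal E_1(u+\phi)-\mathcal E_1(u)=\int_\Omega(\Delta\phi)^2\dd x+\int_D\int_{\mathbb S^2}\mathcal D,
\]
where
\[
\mathcal D:=\int_0^Rr^2\chi_{\{w+f>0\}}\dd r-\frac{\rho^3}3-\frac{\rho f(\rho)}{\Lambda\beta(\rho)}
\]
and the last term is read as zero if $\rho=0$. By \eqref{eq:hardy} and $\Lambda^2>135$, it suffices to show that $\mathcal D\geq-15\Lambda^{-2}I$.

This is trivial if $\rho=0$, so let $\rho>0$. Let $\tau\in[0,R)$ be the smallest radius with $w+f\leq0$, and put $d:=|\sqrt\tau-\sqrt\rho|$. The integral in $\mathcal D$ is at least $\tau^3/3$, and by \eqref{eq:half}
\[
f(\rho)\leq-w(\tau)+2d\sqrt I=\Lambda\int_\rho^\tau r\beta(r)\dd r+2d\sqrt I .
\]
By \eqref{eq:beta} the function $\beta(r)/\sqrt r$ is nonincreasing. For both signs of $\tau-\rho$ this implies
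\[
\frac{\rho}{\beta(\rho)}\int_\rho^\tau r\beta(r)\dd r\leq\int_\rho^\tau\rho^{1/2}r^{3/2}\dd r .
\]
The substitution $\sqrt r=(1-t)\sqrt\rho+t\sqrt\tau$ gives
\[
\int_\rho^\tau\big(r^2-\rho^{1/2}r^{3/2}\big)\dd r=2d^2\int_0^1r^2\,t\dd t\geq2d^2\rho^2\int_0^1(1-t)^4\,t\dd t=\frac{\rho^2d^2}{15}.
\]
Altogether $\mathcal D\geq\frac1{15}\rho^2d^2-2\Lambda^{-1}\rho d\sqrt I\geq-15\Lambda^{-2}I$.
\end{proof}

It remains to find critical points. Here it helps that $y$ is three-dimensional. With $\tilde\Delta:=\partial_r^2+\Delta_z$ one has $\Delta(J/r)=(\tilde\Delta J)/r$ for functions $J=J(r,z)$. In the variables $(r,z)\in\R^{n-2}$ the free boundary is the graph of $\rho$, which stays smooth when the tube pinches.

\begin{lemma}\label{lem:build}
Let $\rho:\overline D\to[0,R)$ be smooth. Let $P$ be a smooth function of $(r^2,z)$ on $\overline\Omega$ that vanishes for $r=\rho(z)$, and suppose that $\beta_0:=-P_r/r$ satisfies $\beta_0\geq2$ and $r\partial_r\beta_0\leq\beta_0/4$. Let $J$ be smooth on $[-R,R]\times\overline D$, with
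\begin{equation}\label{eq:jets}
J=J_r=J_{rr}=0,\qquad J_{rrr}=-\frac1{2\beta_0\,(1+|\nabla\rho|^2)^2}\qquad\text{for }r=\rho(z).
\end{equation}
Define
\[
w:=\Lambda P+\Lambda^{-1}\chi_{\{r>\rho\}}\frac Jr,\qquad
g:=\Lambda\Delta^2P+\Lambda^{-1}\chi_{\{r>\rho\}}\frac{\tilde\Delta^2J}r .
\]
Suppose that $\varphi\in C^\infty(\overline\Omega)$ satisfies $\Delta^2\varphi=-g$. If $\Lambda$ is large, then $u:=w+\varphi$ is a minimizer of $\mathcal E_1$ and $\{w>0\}=\{r<\rho(z)\}$. Its singular set consists of the points $(0,z)$ with $z\in D\cap\partial\{\rho>0\}$.
\end{lemma}

\begin{proof}
Let $Y:=\chi_{\{r>\rho\}}J/r$. By \eqref{eq:jets}, $Y$ is of class $C^2$ for $r>0$. Since $0\leq r-\rho\leq r$ on its support, we have $|Y|\leq Cr^2$, $|\nabla Y|\leq Cr$ and $|D^2Y|\leq C$. Hence $w\in C^{1,1}$, and the function $\beta$ of Lemma \ref{lem:crit} satisfies
\[
\beta=\beta_0+O(\Lambda^{-2}),\qquad r\beta_r=r\partial_r\beta_0+O(\Lambda^{-2}),\qquad \beta=\beta_0\ \text{ for }r=\rho(z)>0 .
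\]
So \eqref{eq:beta} holds for large $\Lambda$. In particular $\{w>0\}=\{r<\rho(z)\}$, and $\nabla w\neq0$ at the zeros of $w$ with $r>0$. At a zero with $r=0$ the function $\rho$ vanishes, hence so does $\nabla\rho$, and therefore $\nabla w=0$. This identifies $\Sigma$.

To verify \eqref{eq:crit}, let $\phi\in C_0^\infty(\Omega)$ and put $\Phi(r,z):=r\int_{\mathbb S^2}\phi(re,z)\dd\Hm^2(e)$. This is a smooth function on $\R^{n-2}$. We use Green's formula in the smooth domain $\{r>\rho(z)\}$. By \eqref{eq:jets} only one boundary term survives:
\begin{align*}
\int_\Omega Y\Delta^2\phi\dd x&=\int_{\{r>\rho\}}J\,\tilde\Delta^2\Phi\dd r\dd z\\
&=\int_{\{r>\rho\}}\Phi\,\tilde\Delta^2J\dd r\dd z+\int_D(1+|\nabla\rho|^2)^2\,(J_{rrr}\Phi)(\rho(z),z)\dd z\\
&=\int_{\Omega\cap\{r>\rho\}}\phi\,\frac{\tilde\Delta^2J}r\dd x-\int_D\frac{\Phi(\rho(z),z)}{2\beta_0(\rho(z),z)}\dd z .
\end{align*}
Since $\Delta^2\varphi=-g$, the volume terms cancel in $\int\Delta u\,\Delta\phi$, and we obtain \eqref{eq:crit}. Now Lemma \ref{lem:crit} applies.
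\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) Let
\[
P:=z_1^4-r^2-\tfrac15r^4 .
\]
Since $\Delta^2z_1^4=24$ and $\Delta^2r^4=120$, this polynomial is biharmonic. It vanishes for $r=\rho(z_1)$, where $\rho\geq0$ is the analytic function defined by $\rho\sqrt{1+\rho^2/5}=z_1^2$. Moreover $\beta_0=2+\frac45r^2$ has the required properties for $r\leq\frac12$. The curve $r=\rho(z_1)$ and the data \eqref{eq:jets} are analytic. By the Cauchy--Kovalevskaya theorem there is a solution $J(r,z_1)$ of $\tilde\Delta^2J=0$ with these data near the origin. Let $R$ be small and let $D$ be the ball of radius $R$ about $0$. Then $g=0$, and Lemma \ref{lem:build} applies with $\varphi=0$.

(ii) Let $R=1$ and let $D$ be a ball containing $K$. Choose a smooth function $\rho:\R^{n-3}\to[0,\frac12]$ whose zero set is $K$, and put $P:=\rho^2-r^2$, so that $\beta_0=2$. In the coordinates $(t,z)$ with $t=r-\rho(z)$, the operator $\tilde\Delta^2$ equals $(1+|\nabla\rho|^2)^2\partial_t^4$ plus terms with fewer $t$-derivatives. Hence \eqref{eq:jets} and the equation $\tilde\Delta^2J=0$ determine a formal power series in $t$ whose coefficients are smooth functions of $z$. By Borel's lemma there is a smooth $J$ that satisfies \eqref{eq:jets} and for which $\tilde\Delta^2J$ vanishes to infinite order at $r=\rho(z)$.

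Then $\chi_{\{r>\rho\}}\tilde\Delta^2J$ is a smooth function of $(r,z)$ that vanishes for $r\leq0$. It follows that $g$ is a smooth function on $\R^n$. We obtain $\varphi$ by cutting off $g$ outside $\overline\Omega$ and convolving with the fundamental solution of $-\Delta^2$. Since $K$ has no interior points, $\partial\{\rho>0\}=K$, and Lemma \ref{lem:build} gives $\Sigma=\{0\}\times K$.
\end{proof}

\begin{remark}
The minimizer in Theorem \ref{thm2} (i) is not of class $C^2$. As one approaches the origin, $u_{rr}$ tends to $-2\Lambda$ inside the tube and to $-2\Lambda-\frac1{12\Lambda}$ along $\{z=0\}$. So the $C^2$-regularity proved in \cite{M2D} for positive Navier data in the plane does not extend to minimizers with general data in dimension four.
\end{remark}

\begin{remark}
Some questions are not settled here. For $\varphi=0$ we expect that $\Sigma$ has dimension at most $n-4$, as in Theorem \ref{thm2} (i). By Theorem \ref{thm3} this only concerns the points of $\Sigma_-$ with $\rank A=3$, and by Theorem \ref{thm2} (ii) a proof would have to use more than the smoothness of $\varphi$. We do not claim that the bound in Corollary \ref{cor4} is sharp. For $\Bgeo$ we have not studied the existence of minimizers or of singular examples.
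\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} H.~W. Alt and L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981), 105--144.

\bibitem{ASW} J. Andersson, H. Shahgholian and G.~S. Weiss, \emph{On the singularities of a free boundary through Fourier expansion}, Invent. Math. \textbf{187} (2012), 535--587.

\bibitem{Caf} L.~A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.

\bibitem{CF} L.~A. Caffarelli and A. Friedman, \emph{The obstacle problem for the biharmonic operator}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{6} (1979), 151--184.

\bibitem{DHN} G. De Philippis, J. Hirsch and M. Nahon, \emph{Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}, arXiv:2609.12180.

\bibitem{DKV} S. Dipierro, A. Karakhanyan and E. Valdinoci, \emph{A free boundary problem driven by the biharmonic operator}, Pure Appl. Anal. \textbf{2} (2020), 875--942.

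\bibitem{Giu} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GM1} H.-C. Grunau and M. M\"uller, \emph{A biharmonic analogue of the Alt-Caffarelli problem}, Math. Ann. \textbf{390} (2024), 5259--5297.

\bibitem{GM2} H.-C. Grunau and M. M\"uller, \emph{Global minimizers for a two-sided biharmonic Alt-Caffarelli problem}, arXiv:2601.10297.

\bibitem{LU} O.~A. Ladyzhenskaya and N.~N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{LN} J. Lamboley and M. Nahon, \emph{Boundary regularity of a fourth order Alt-Caffarelli problem and applications to the minimization of the critical buckling load}, preprint, 2025.

\bibitem{MW} R. Monneau and G.~S. Weiss, \emph{An unstable elliptic free boundary problem arising in solid combustion}, Duke Math. J. \textbf{136} (2007), 321--341.

\bibitem{Mor} C.~B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

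\bibitem{M2D} M. M\"uller, \emph{The biharmonic Alt-Caffarelli problem in 2D}, Ann. Mat. Pura Appl. (4) \textbf{201} (2022), 1753--1799.

\bibitem{Mpoly} M. M\"uller, \emph{Polyharmonic equations involving surface measures}, Interfaces Free Bound. \textbf{26} (2024), 61--78.

\bibitem{Maniso} M. M\"uller, \emph{An anisotropic Alt-Caffarelli problem of higher order}, arXiv:2505.20923.

\bibitem{Mgraph} M. M\"uller, \emph{An Alt-Caffarelli problem for elastic graphs}, arXiv:2610.34447.

\bibitem{Sch} D.~G. Schaeffer, \emph{Some examples of singularities in a free boundary}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 133--144.

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol.~3, Canberra, 1983.

\end{thebibliography}

\end{document}
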